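\documentclass[11pt]{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amssymb}
\usepackage[linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\Gamma}
\newcommand{\AG}{A_\Gamma}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\fc}{\mathfrak c}
\newcommand{\FR}{\mathrm{FR}}
\newcommand{\hFR}{\widehat{\mathrm{FR}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
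\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Asc}{Asc}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vcd}{vcd}

\title{Virtual duality for automorphism groups of RAAGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly when the outer automorphism group of a right-angled Artin group $\AG$ is a virtual duality group. The answer is a Cohen--Macaulay condition on certain subgraphs of $\G$. More generally, for every graph and every field we find all degrees in which $\Out(\AG)$ has nonzero cohomology with group ring coefficients. The main step is a computation of this cohomology for automorphism groups of free products, which extends the duality theorem of Bestvina and Feighn for $\Out(F_n)$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The quotient of a symmetric space by an arithmetic group need not be compact. Borel and Serre \cite{BS} remedied this by attaching a boundary to the symmetric space, and from the homotopy type of that boundary they deduced that arithmetic groups satisfy a twisted form of Poincar\'e duality. In the language of Bieri and Eckmann \cite{BE} they are \emph{virtual duality groups}: some finite index subgroup $H$ has a module $D$ with natural isomorphisms $H^j(H;M)\cong H_{d-j}(H;D\otimes M)$. Harer \cite{Harer} proved the same for mapping class groups using Teichm\"uller space, and Bestvina and Feighn \cite{BF} proved it for $\Out(F_n)$ using Outer space. In each case the content of the theorem is that $H^*(H;\Z H)$, which records the topology of the group at infinity, is torsion-free and lives in one degree.

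The \emph{right-angled Artin group (RAAG)} $\AG$ of a finite simplicial graph $\G$ is generated by the vertices of $\G$, subject to the relations that adjacent vertices commute. As $\G$ runs from complete to edgeless, $\Out(\AG)$ runs from $\GL(n,\Z)$ to $\Out(F_n)$, and many theorems that hold at both ends hold throughout. Thus $\Out(\AG)$ has finite virtual cohomological dimension \cite{ChV}, and even a finite index subgroup with a finite classifying space \cite{DW}. Bregman, Charney and Vogtmann \cite{BCV} have constructed a contractible outer space $\mathcal O_\G$ on which it acts with finite stabilizers, building on the construction in \cite{CSV} for the untwisted subgroup $U(\AG)$.

Duality is an exception. With the theorems of Borel--Serre and Bestvina--Feighn in mind, the authors of \cite{BCV} ask about the structure of $\mathcal O_\G$ at infinity, and they point out that any answer must account for the examples of Br\"uck and Wade \cite{BW} in which $\Out(\AG)$ is not a virtual duality group. Those examples rest on a theorem of Brady and Meier \cite{BM}: a RAAG is itself a duality group if and only if the flag complex of its graph is Cohen--Macaulay. Wiedmer \cite{Wiedmer} later showed that every RAAG has finite index in some $\Out(\AG)$. The problem of deciding which graphs give duality remained open, and in this paper we solve it.

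Let $v$ be a vertex of $\G$, and let $C$ be a component of the complement of its star $\st(v)$. We write $\Theta(C)$ for the full subgraph spanned by all vertices $u$ such that $C$ is a component of $\G\setminus\st(u)$. Call a graph Cohen--Macaulay if its flag complex is. Our main theorem is the following.

\begin{theorem}\label{thm:main}
For any finite graph $\G$ the following are equivalent.
\begin{enumerate}
\item $\Out(\AG)$ is a virtual duality group.
\item $U(\AG)$ is a virtual duality group.
\item $\Theta(C)$ is Cohen--Macaulay for every vertex $v$ and every component $C$ of $\G\setminus\st(v)$.
\end{enumerate}
The group $\Aut(\AG)$ is a virtual duality group if and only if these conditions hold and $\G$ is Cohen--Macaulay.
\end{theorem}

For example, duality holds for every connected triangle-free graph, and the smallest RAAG for which it fails is $\Z^2*F_2$. Theorem~\ref{thm:main} is a consequence of Theorem~\ref{thm:degrees}, which gives for every $\G$ and every field $\F$ all of the degrees in which $H^*(\Out(\AG);\F\Out(\AG))$ is nonzero.

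The main difficulty lies with free products. Let $G=G_1*\dots*G_k*F_n$. The \emph{Fouxe-Rabinovitch group} $\FR$ of this decomposition consists of the outer automorphisms of $G$ that restrict to a conjugation on each $G_i$. Day and Wade \cite{DW} showed that $\Out(\AG)$ is built out of such groups, abelian groups and copies of $\GL(m,\Z)$, and the question of when they are virtual duality groups is raised in \cite{BW}. Apart from $\Out(F_n)$, the principal known case is the pure symmetric group, where $n=0$ and every $G_i$ is $\Z$; this is due to Brady, McCammond, Meier and Miller \cite{BMMM}.

Fix a field $\F$, and for a group $H$ set
$$\sigma(H)=\{j\mid H^j(H;\F H)\neq0\}.$$
We add sets of integers elementwise, and write $m\cdot A$ for the $m$-fold sum $A+\dots+A$, with $0\cdot A=\{0\}$.

\begin{theorem}\label{thm:FR}
Let $G=G_1*\dots*G_k*F_n$ with $k\geq1$ and $r=k+n\geq2$. Suppose that each $G_i$ is nontrivial and has a finite classifying space, and that the centers of the $G_i$ are finitely generated, of total rank $z$. Then
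$$\sigma(\FR)=\bigcup_m\Big(2r-2-z+\sum_{i=1}^k m_i\cdot\big(\sigma(G_i)-1\big)\Big),$$
where $m$ runs over the $k$-tuples of positive integers with $2\leq m_1+\dots+m_k\leq 2r-2$.
\end{theorem}

When the $G_i$ are free this set is a single number. As a by-product we find that the stabilizer in $\Out(F_n)$ of any finite set of conjugacy classes is a virtual duality group (Corollary~\ref{cor:McCool}).

Here is an outline of the proof. The group $\FR$ acts on the spine of the Guirardel--Levitt outer space \cite{GL07}, but with infinite stabilizers. We replace the spine by a locally finite complex $E$ whose points are marked graphs attached to classifying spaces for the $G_i$, and we stratify $E$ by the numbers $m_i$ of edges that are attached to each. Every stratum is a union of products of a space of trees with a space of attaching points. We show that the space of trees has compactly supported cohomology only in its top dimension. For this we follow the strategy of Bestvina and Feighn, as streamlined by Bux, Smillie and Vogtmann \cite{BSV}: we order the ``roses'' by a norm like that of Culler and Vogtmann \cite{CuV}, and study the ascending blowups of each rose. We then prove that no cohomology cancels between different strata. The reason is that every class on a stratum can be supported where the attaching points are distinct, and this set is open in $E$.

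To pass to RAAGs we need to know exactly which Fouxe-Rabinovitch groups occur in $\Out(\AG)$. The decomposition in \cite{DW} is recursive and depends on choices. Using the generating sets found in that paper, we replace it by an explicit normal series with one step for each minimal separator of $\G$.

Several questions remain. We do not construct a bordification of $\mathcal O_\G$, although Theorem~\ref{thm:degrees} says in which degrees a proper, cocompact, contractible one must have compactly supported cohomology. Can its boundary be described so as to exhibit the dualizing module? Our results are homological, whereas Bestvina and Feighn also control homotopy groups at infinity. Which groups $\Out(\AG)$ are simply connected at infinity? Finally, we use in an essential way that the $G_i$ are infinite, and it would be interesting to allow finite factors.

The sections are arranged as follows. Section~\ref{sec:prelim} collects background. In Section~\ref{sec:E} we construct and stratify the space $E$. Section~\ref{sec:splits} treats the finite complexes that describe ascending blowups, and in Section~\ref{sec:strata} we use them to compute the cohomology of the strata. Theorem~\ref{thm:FR} is proved in Section~\ref{sec:FR}. In Section~\ref{sec:separators} we construct the normal series for $\Out(\AG)$, and in Section~\ref{sec:duality} we prove Theorem~\ref{thm:main}.

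\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and automorphisms}

Let $V$ be the vertex set of $\G$. We identify a subset $S\subseteq V$ with the full subgraph that it spans, and write $A_S$ for the subgroup that it generates. The \emph{link} $\lk(v)$ is the set of neighbors of $v$, and $\st(v)=\lk(v)\cup\{v\}$. We put $\lk(S)=\bigcap_{s\in S}\lk(s)$, with $\lk(\emptyset)=V$. The normalizer of $A_S$ is $A_S\times A_{\lk(S)}$, and the center $Z(A_S)$ is generated by the vertices $s\in S$ with $S\subseteq\st(s)$; see \cite{CCV}.

A graph $\Lambda$ whose largest clique has $d$ vertices is \emph{Cohen--Macaulay} if, for every clique $\tau$ (including the empty one) and every field, the flag complex of $\lk_\Lambda(\tau)$ has reduced cohomology only in degree $d-|\tau|-1$. The empty complex has reduced cohomology $\F$ in degree $-1$. Thus the empty graph is Cohen--Macaulay, and a disconnected graph is Cohen--Macaulay if and only if it has no edges.

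We use three kinds of automorphisms, each fixing the generators that are not mentioned.
\begin{itemize}
\item The \emph{inversion} of $v$ sends $v$ to $v^{-1}$.
\item If $v\neq x$ and $\lk(v)\subseteq\st(x)$, the \emph{transvection} of $v$ by $x$ sends $v$ to $vx$. It is a \emph{fold} if $v$ and $x$ are not adjacent.
\item If $J$ is a union of components of $\G\setminus\st(x)$, the \emph{partial conjugation} of $J$ by $x$ sends each $v\in J$ to $xvx^{-1}$.
\end{itemize}
They generate a subgroup $\Out^0(\AG)$ of finite index in $\Out(\AG)$ \cite{Lau,Ser}. Inversions, folds and partial conjugations generate a subgroup $U^0(\AG)$. It has finite index in the \emph{untwisted subgroup} $U(\AG)$, which is obtained by adjoining the graph automorphisms.

\begin{theorem}[{\cite[Theorem D]{DW}}]\label{thm:DW}
Let $\mathcal H$ be a family of subgraphs of $\G$. The group of elements of $\Out^0(\AG)$ that restrict to a conjugation on $A_\Delta$ for each $\Delta\in\mathcal H$ is generated by the inversions, transvections and partial conjugations that it contains.
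\end{theorem}

A group has \emph{type VF} if some finite index subgroup has a finite classifying space. The groups $\Out(\AG)$, $\Aut(\AG)$ and $U(\AG)$ all have type VF \cite{CSV,DW}.

\subsection{Cohomology with group ring coefficients}

Cohomology of spaces is taken with coefficients in $\F$. The set $\sigma(H)$ does not change on passing to a finite index subgroup. If $H$ acts properly and cocompactly on a contractible complex $X$, then $H$ has type $FP_\infty$ and $H^*(H;\F H)=H^*_c(X)$; see \cite[Chapter VIII]{Brown}. We call $H$ \emph{pure} if $\sigma(H)$ is a single integer that does not depend on $\F$. The next two lemmas are standard, and we include their short proofs.

\begin{lemma}\label{lem:pure}
Let $H$ have type VF. Then $\sigma(H)$ is nonempty, and $\vcd(H)$ is the largest integer that lies in $\sigma(H)$ for some field. Moreover $H$ is a virtual duality group if and only if it is pure.
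\end{lemma}

\begin{proof}
We may assume that $H$ has a finite classifying space. If the dual of a finite free $\F H$-resolution of $\F$ were acyclic it would be contractible, and so would the resolution. Hence $\sigma(H)\neq\emptyset$.

Put $M^j=H^j(H;\Z H)$. By \cite[VIII.6.7 and VIII.10.1]{Brown}, the cohomological dimension $d$ is the largest $j$ with $M^j\neq0$, and $H$ is a duality group if and only if $M^d$ is torsion-free and all other $M^j$ vanish. There are exact sequences
$$0\to M^j\otimes\F\to H^j(H;\F H)\to\operatorname{Tor}(M^{j+1},\F)\to0.$$
The module $M^d$ is finitely generated, so it either contains an element of infinite order or has finite exponent. In both cases $M^d\otimes\F\neq0$ for some $\F$, which proves the statement about $\vcd(H)$. The sequences show that a duality group is pure. Conversely, if $H$ is pure they show that $M^j$ is torsion for $j<d$ and torsion-free for $j\leq d$.
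\end{proof}

In particular polycyclic groups, $\GL(n,\Z)$ and $\Out(F_n)$ are pure \cite{BE,BS,BF}. In an extension whose kernel has type $FP_\infty$, the middle group has type $FP_\infty$ if and only if the quotient does \cite[Proposition 2.7]{Bieri}.

\begin{lemma}[{cf.\ \cite[Section 17.3]{Geo}}]\label{lem:extension}
If $1\to N\to H\to Q\to1$ is an exact sequence of groups of type $FP_\infty$, then $\sigma(H)=\sigma(N)+\sigma(Q)$.
\end{lemma}

\begin{proof}
The Lyndon--Hochschild--Serre spectral sequence with coefficients $\F H$ has
$$E_2^{p,q}=H^p(Q;\F Q)\otimes H^q(N;\F N).$$
Let $I$ be the module of functions $H\to\F$ with finite support on each coset of $N$. It is coinduced from $\F N$, so its spectral sequence consists of the groups $H^q(N;\F N)$ in the column $p=0$. Pointwise multiplication $\F Q\otimes I\to\F H$ pairs the spectral sequences, and $E_2^{p,q}(\F H)$ is spanned by products of classes in $E_2^{p,0}(\F Q)$ and $E_2^{0,q}(I)$. These are permanent cycles, so all differentials vanish.
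\end{proof}

For RAAGs, Jensen and Meier \cite{JM} showed that $H^j(A_\Lambda;\Z A_\Lambda)$ is a direct sum of copies of the groups $\widetilde H^{j-|\tau|-1}(\lk_\Lambda(\tau);\Z)$, where every clique $\tau$ occurs and links are regarded as flag complexes. Therefore
\begin{equation}\label{eq:JM}
\sigma(A_\Lambda)=\{j\mid \widetilde H^{j-|\tau|-1}(\lk_\Lambda(\tau))\neq0\text{ for some clique }\tau\}.
\end{equation}
The largest element of this set is the size of the largest clique, whatever the field, and $A_\Lambda$ is pure if and only if $\Lambda$ is Cohen--Macaulay.

\subsection{The spine for a free product}

From here through Section~\ref{sec:FR} we fix $G=G_1*\dots*G_k*F_n$ as in Theorem~\ref{thm:FR}. Then $G$ is torsion-free and centerless, and each $G_i$ is infinite. Let $\cP=\bigsqcup_iG/G_i$, and write $G_p$ for the stabilizer of $p\in\cP$.

A \emph{Grushko tree} is a simplicial tree $T$ with a minimal $G$-action, trivial edge stabilizers and no vertices of valence two, in which the $G$-set of vertices with nontrivial stabilizer is $\cP$. These vertices are \emph{special} and the others are \emph{ordinary}. Each edge divides $\cP$ into two nonempty parts. Different edges give different partitions, and the partitions determine $T$. We identify edges with their partitions.

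The quotient $T/G$ is a finite graph with first Betti number $n$. Let $m_i(T)\geq 1$ be the valence of its $i$-th special vertex. We call $m=(m_1,\dots,m_k)$ the \emph{valence vector} of $T$, and set
$$|m|=m_1+\dots+m_k,\qquad d(m)=2r-2-|m|.$$
By an Euler characteristic count, $d(m)$ is the sum of $\operatorname{valence}(x)-2$ over the ordinary vertices $x$ of $T/G$. So there are at most $d(m)$ such vertices.

A set $F$ of orbits of edges is a \emph{forest} if collapsing these edges gives a Grushko tree $T/F$. Equivalently, $F$ contains no cycle of the graph obtained from $T/G$ by identifying all special vertices. Maximal forests are the spanning trees of that graph, so $|F|\leq d(m)$. A \emph{rose} is a Grushko tree with no ordinary vertices. Thus $T/F$ is a rose exactly when $F$ is maximal.

The \emph{spine} $K$ is the geometric realization of the poset of Grushko trees, ordered by collapse. Guirardel and Levitt proved that it is contractible \cite{GL07}. As in \cite{HV}, its simplices assemble into cubes $[0,1]^F$, one for each pair $(T,F)$. The face $t_e=1$ of this cube is $(T,F\setminus e)$ and the face $t_e=0$ is $(T/e,F\setminus e)$.

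\section{A cocompact space for a free product}\label{sec:E}

In this section we resolve the infinite stabilizers of $K$ by recording where each edge is attached to a classifying space for $G_i$. For $n=0$, related spaces were used by Griffin \cite{Griffin}.

\subsection{Definition of $E$}

Choose finite simplicial complexes $X_i$ that are classifying spaces for the $G_i$, and set
$$X=\bigsqcup_iX_i,\qquad Y=\bigsqcup_iG\times_{G_i}\widetilde X_i.$$
Then $G$ acts freely on $Y$ with quotient $X$, and $Y$ has one contractible component $Y_p$ for each $p\in\cP$.

Let $\hFR$ be the group of homeomorphisms of $Y$ that normalize $G$ and cover the identity of $X$, modulo $G$. Such a homeomorphism induces an automorphism $\alpha$ of $G$ and agrees on $\widetilde X_i$ with some $g_i\in G$, so $\alpha$ restricts to conjugation by $g_i$ on $G_i$. Conversely, any such $(\alpha;g_1,\dots,g_k)$ defines a homeomorphism $[g,x]\mapsto[\alpha(g)g_i,x]$. Since the centralizer of $G_i$ in $G$ is $Z(G_i)$, we obtain an exact sequence
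\begin{equation}\label{eq:center}
1\to \textstyle\prod_iZ(G_i)\to\hFR\to\FR\to1.
\end{equation}

\begin{definition}
A \emph{direction} of a Grushko tree $T$ at $p\in\cP$ is a pair $h=(p,U_h)$, where $U_h$ is the set of special vertices in a component of $T\setminus\{p\}$. Let $Y(T)$ be the space of equivariant maps $y$ from the set of all directions to $Y$ that send the directions at $p$ into $Y_p$, for every $p$.
\end{definition}

The group $G$ acts freely on directions, so a choice of orbit representatives identifies $Y(T)$ with $\prod_i\widetilde X_i^{m_i}$. Each direction of $T/F$ at $p$ is contained in a unique direction of $T$ at $p$. This gives a surjection on directions, and hence an embedding $Y(T)\hookrightarrow Y(T/F)$. With suitable representatives it is a product of diagonal maps. We order the vertices of each $X_i$ and give $Y(T)$ the resulting product triangulation, so that these embeddings are simplicial.

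Let $E$ be the CW complex obtained from the disjoint union of the spaces $[0,1]^F\times Y(T)$, over all cubes $(T,F)$, by gluing faces as in $K$. On the face $t_e=0$ we use the embedding $Y(T)\hookrightarrow Y(T/e)$. A point of $E$ is thus a tree $T$ with invariant edge lengths in $(0,1]$, such that the edges of length less than $1$ form a forest, together with a point $y\in Y(T)$. The homeomorphisms defining $\hFR$ permute the components $Y_p$, and hence the Grushko trees. This gives a cellular action of $\hFR$ on $E$.

\begin{proposition}\label{prop:E}
The complex $E$ is contractible and locally finite, and $\hFR$ acts on it properly and cocompactly.
\end{proposition}

\begin{proof}
Each $Y(T)$ is contractible. By induction over the skeleta of $K$ and the gluing lemma for homotopy equivalences, the projection $E\to K$ is a homotopy equivalence.

Given a point of $E$, cut $T$ apart at its special vertices, and attach the loose end corresponding to the direction $h$ to the point $y(h)\in Y$. The result $W$ is a tree of contractible spaces with a free $G$-action. So it is the universal cover of $W/G$, which consists of $X$ with a finite metric graph attached. Given two points of $E$, lifting gives a bijection between the maps $W/G\to W'/G$ that are the identity on $X$ and isomorphisms on the attached metric graphs, and the elements of $\hFR$ that carry the first point to the second. It follows that stabilizers are finite. Since $X$ is finite and the graphs have boundedly many edges, there are finitely many orbits of cells. Together these facts imply that $E$ is locally finite.
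\end{proof}

\subsection{Strata}

Collapsing an edge between two ordinary vertices does not change the set of directions. Collapsing an edge between an ordinary and a special vertex strictly increases $|m|$. Collapses of the first kind generate an equivalence relation on Grushko trees, and we refer to its equivalence classes simply as \emph{classes}. All trees in a class $\fc$ have the same directions, the same valence vector, and the same space $Y(T)$, which we call $Y_\fc$.

Let $K_\fc\subseteq K$ be the union of the open cubes $(T,F)$ with $T\in\fc$. Let $E_\ell$ be the part of $E$ where $|m(T)|=\ell$, and $E_{\leq\ell}$ the part where $|m(T)|\leq\ell$. Then $E_{\leq\ell}$ is open in $E$, the stratum $E_\ell$ is closed in $E_{\leq\ell}$, and
\begin{equation}\label{eq:strata}
E_\ell=\bigsqcup_{\fc}K_\fc\times Y_\fc,
\end{equation}
where the disjoint union is over the classes with $|m|=\ell$.

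The groups $H^*_c(K_\fc)$ are computed by the complex $C(\fc)$ of finitely supported cellular cochains. It has a basis consisting of the cubes $(T,F)$ with $T\in\fc$, graded by $|F|$, and
\begin{equation}\label{eq:delta}
\delta(T,F)=\sum_e\pm(T,F\cup e)+\sum_{T'/e=T}\pm(T',F\cup e).
\end{equation}
The first sum is over the $e\notin F$ for which $F\cup e$ is a forest, and the second is over trees $T'\in\fc$.

\section{Complexes of ascending splits}\label{sec:splits}

This section is independent of the last. Its result is modeled on the analysis of ascending links in \cite{BF,BSV}. We need a more flexible hypothesis than is used there, since an element may be coupled with many others.

Let $L$ be a finite set with $|L|\geq3$, and let $\omega$ be a positive symmetric function on pairs of distinct elements of $L$. For disjoint subsets put $\omega(A,B)=\sum_{a\in A,\,b\in B}\omega(a,b)$, and let $w(A)=\omega(A,L\setminus A)$. A \emph{split} is a partition of $L$ into two sides, each with at least two elements. Its \emph{weight} is $w(A)$ for either side $A$. Two splits are \emph{compatible} if a side of one is disjoint from a side of the other. A set of pairwise compatible splits has at most $|L|-3$ members.

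\begin{definition}\label{def:couples}
A \emph{couple} is a pair $\{x,y\}$ of distinct elements of $L$ together with a real number $c$, its \emph{threshold}. A nonempty finite family of couples is \emph{admissible} if every $x$ that belongs to some couple belongs to one with threshold at most $w(x)$. A split is \emph{ascending} if it separates some couple whose threshold is less than the weight of the split. Let $\Asc(L)$ be the simplicial complex of sets of pairwise compatible ascending splits.
\end{definition}

\begin{lemma}\label{lem:convex}
Let $x\neq y$ be in $L$, and let $c\leq\min\{w(x),w(y)\}$. Let $\pi$ be a partition of $L\setminus\{x,y\}$ into $t$ parts. Consider the poset of unions $Z$ of some, but not all, of the parts, such that $Z\neq\emptyset$ and $w(Z\cup\{x\})>c$. Its order complex is either contractible or a sphere of dimension $t-2$.
\end{lemma}

\begin{proof}
If $t=1$ the poset is empty, so assume $t\geq2$. For $u\in\R^\pi$ define
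\begin{align*}
f(u)={}&\sum_{\{A,B\}\subseteq\pi}\omega(A,B)\,|u_A-u_B|+\sum_{A\in\pi}\big(\omega(y,A)-\omega(x,A)\big)u_A\\
&+(w(x)-c)\max u-(w(y)-c)\min u.
\end{align*}
This function is convex and positively homogeneous. It is unchanged when a constant is added to $u$, so it is defined on $\R^\pi/\R$. It is linear on each cone of the fan cut out by the hyperplanes $u_A=u_B$. The rays of this fan are spanned by the indicator functions of the nonempty proper unions $Z$ of parts, and direct substitution gives $f(1_Z)=w(Z\cup\{x\})-c$.

The fan triangulates the sphere $S^{t-2}$ of rays as the order complex of all such $Z$. The complex in the statement is the full subcomplex on the vertices where $f>0$. By linearity on cones, it is a deformation retract of the subset $\{f>0\}$ of the sphere.

If $f$ is positive on the whole sphere we are done. Otherwise choose $u_0\neq0$ in $\R^\pi/\R$ with $f(u_0)\leq0$. Since $\omega$ is positive we have $f(u_0)+f(-u_0)>0$, so $f(-u_0)>0$. If $f(u)>0$ and $s\geq0$, then
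$$f(u-su_0)\geq f(u)-sf(u_0)>0.$$
Letting $s\to\infty$ contracts $\{f>0\}$ to the ray through $-u_0$.
\end{proof}

\begin{proposition}\label{prop:asc}
For an admissible family of couples, $\widetilde H^j(\Asc(L))=0$ unless $j=|L|-4$.
\end{proposition}

\begin{proof}
Grade the augmented cochain complex of $\Asc(L)$ by the number of splits. We show by induction on $|L|$ that its cohomology lies in degree $|L|-3$. If $|L|=3$ there are no splits and this is clear.

Choose a couple $\{x,y\}$ whose threshold $c$ is least. By admissibility $c\leq\min\{w(x),w(y)\}$. A split that separates $x$ from $y$ is ascending if and only if its weight exceeds $c$. Every other split has a side containing neither $x$ nor $y$, which we call its inner side. The inner sides occurring in a simplex are nested or disjoint. The maximal ones, together with the remaining singletons, form a partition $\pi$ of $L\setminus\{x,y\}$.

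Adding a split to a simplex either preserves $\pi$ or makes it coarser. So filtering by the number of parts gives one graded piece for each $\pi$ that occurs. This piece is a tensor product of the following augmented cochain complexes.
\begin{itemize}
\item There is one factor for the splits separating $x$ from $y$. It comes from the complex of Lemma~\ref{lem:convex}, so its cohomology lies in degree $t-1$, where $t$ is the number of parts.
\item For each part $A$ with $|A|\geq2$ there is one factor for the splits whose inner side is properly contained in $A$. It is shifted by one to account for the split $\{A,L\setminus A\}$ itself.
\end{itemize}
The second kind of factor comes from $\Asc(L_A)$, where $L_A=A\cup\{*\}$ is obtained by identifying $L\setminus A$ to a point, adding weights, and retaining the images of the couples that meet $A$. This family is admissible. Indeed, elements of $A$ keep their weights and their couples, and since $\{A,L\setminus A\}$ is ascending, the point $*$ lies in a couple with threshold less than $w(A)=w(*)$. As $|L_A|<|L|$, the shifted factor has its cohomology in degree $|A|-1$ by induction.

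Every graded piece therefore has its cohomology in degree
$$(t-1)+\sum_{A\in\pi}(|A|-1)=|L|-3.\qedhere$$
\end{proof}

\section{Cohomology of the strata}\label{sec:strata}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:strata}
If $\fc$ is a class with valence vector $m$, then $H^j_c(K_\fc)=0$ for $j\neq d(m)$. For a $k$-tuple $m$ of positive integers, there is a class with valence vector $m$ and $H_c^{d(m)}(K_\fc)\neq0$ if and only if $2\leq|m|\leq2r-2$.
\end{theorem}

\subsection{A norm on roses}

Let $\omega$ be a positive, symmetric, $G$-invariant function on pairs of distinct elements of $\cP$. The \emph{weight} $w(e)$ of an edge is the sum of $\omega(p,q)$ over all pairs $\{p,q\}$ separated by $e$. It depends only on the orbit of $e$.

\begin{lemma}
We may choose $\omega$ so that all weights are finite, and so that different orbits of edges in the same Grushko tree have different weights.
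\end{lemma}

\begin{proof}
Let $\{p_j,q_j\}$, $j\geq1$, represent the orbits of pairs, and put $\omega_j=\omega(p_j,q_j)$. Let $d_e(p,q)$ be the number of edges in the orbit of $e$ that separate $p$ from $q$. Since $G$ acts freely on pairs and on edges,
$$w(e)=\sum_j\omega_j\,d_e(p_j,q_j).$$
Fix a Grushko tree $T_0$. It admits an equivariant Lipschitz map to every other Grushko tree, so all of these sums converge if $0<\omega_j<2^{-j}/d_{T_0}(p_j,q_j)$.

The function $d_e$ determines the tree obtained by collapsing all other orbits of edges, since that tree is spanned by the image of $\cP$. So it determines the orbit of $e$. If the $\omega_j$ are chosen independently and uniformly from the intervals above, two given orbits therefore have the same weight with probability zero. By Proposition~\ref{prop:E} there are only countably many Grushko trees, so almost every choice works.
\end{proof}

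Fix such an $\omega$. The \emph{norm} of a rose $R$ is the sum of the weights of its orbits of edges, so that
\begin{equation}\label{eq:norm}
\|R\|=\sum_j\omega_j\,d_R(p_j,q_j).
\end{equation}
Now fix a class $\fc$ with valence vector $m$. A \emph{$\fc$-rose} is a rose that is a collapse of some tree in $\fc$.

\begin{lemma}\label{lem:proper}
There are only finitely many $\fc$-roses of norm less than any given bound.
\end{lemma}

\begin{proof}
Let $T\in\fc$, let $P$ be the closure of a component of $T\setminus\cP$, and let $L=P\cap\cP$. The stabilizer $G_L$ acts freely and cocompactly on $P$. There are finitely many orbits of such sets $L$, and they depend only on $\fc$. If $R$ is a rose obtained by collapsing $T$, then the image of $P$ is a $G_L$-invariant tree $R_L$ with vertex set $L$, and $R$ is the union of these trees. So it is enough to show that there are finitely many possibilities for each $R_L$.

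Fix one $\fc$-rose $R^0$. The identity of $L$ extends to an equivariant surjection $R^0_L\to R_L$ that sends edges to geodesics. By \eqref{eq:norm}, a bound on $\|R\|$ bounds the lengths of these geodesics. Hence there are finitely many possibilities for the induced map of finite graphs $R^0_L/G_L\to R_L/G_L$, up to isomorphism of the target. This map determines $R_L$: two points of $L$ are adjacent in $R_L$ if and only if the path between them in $R^0_L$ maps to a path that is homotopic, relative to its endpoints, to a single edge.
\end{proof}

Let $(T,F)$ be a cube with $T\in\fc$. Since the weights in $T$ are distinct, there is a unique maximal forest $\Phi\supseteq F$ of least total weight. By the usual criterion for minimal spanning trees, it is characterized by the following property.
\begin{quote}
$(\dagger)$ If $a\in\Phi\setminus F$, $e\notin\Phi$, and $(\Phi\setminus a)\cup e$ is a forest, then $w(a)<w(e)$.
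\end{quote}
Put $R(T,F)=T/\Phi$. This is the unique rose of largest norm among the collapses of $T/F$.

In each term of \eqref{eq:delta}, the tree $T/F$ is either unchanged or replaced by one of its collapses. So the associated rose either stays the same or has strictly smaller norm. Using Lemma~\ref{lem:proper}, list the $\fc$-roses as $R_1,R_2,\dots$ in order of nondecreasing norm. The cubes with $R(T,F)\in\{R_1,\dots,R_i\}$ then span a subcomplex of $C(\fc)$. These subcomplexes form an increasing, exhaustive filtration. We write $C(\fc,R)$ for the successive quotient spanned by the cubes with $R(T,F)=R$.

\subsection{Blowups of a rose}

Fix a $\fc$-rose $R$. Its directions are its oriented edges, and they fall into $2r-2$ orbits. Each direction of $R$ is contained in a unique direction of $\fc$ at the same special vertex. We call the fibers of this map \emph{blocks}. Since $G$ acts freely on the directions of $\fc$, it permutes the blocks freely, with $|m|$ orbits. From now on we consider only one block from each orbit. These blocks together contain exactly one direction from each orbit, so
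\begin{equation}\label{eq:blocks}
\sum_B(|B|-1)=d(m).
\end{equation}
Reversing edges induces an involution $h\mapsto\bar h$ on their union.

Suppose that $T\in\fc$ and $T/\Phi=R$. If a block $B$ has at least two elements, the corresponding direction of $T$ begins with an edge of $\Phi$. This edge leads into a finite tree of edges of $\Phi$, from which the edges $h\in B$ emerge. An edge of this finite tree is determined by the set $A\subseteq B$ of directions beyond it, and it cuts off the set $U_A=\bigcup_{h\in A}U_h$ from the rest of $\cP$. In this way the trees $T\in\fc$ that collapse to $R$ correspond bijectively to families $\cA$ of subsets of blocks such that
\begin{itemize}
\item each member of $\cA$ has at least two elements,
\item any two members are nested or disjoint, and
\item every block with at least two elements is a member.
\end{itemize}
Under this correspondence $\Phi=\cA$. We write $w(A)$ for the weight of the edge that cuts off $U_A$. Note that $w(h)=w(\bar h)$.

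A member $A$ of the maximal forest $\cA$ can be exchanged for an edge of $R/G$ if and only if exactly one end of that edge lies in $A$. Accordingly we call $A$ \emph{ascending} if there is an $h\in A$ with $\bar h\notin A$ and $w(h)<w(A)$. By $(\dagger)$, the complex $C(\fc,R)$ has a basis of pairs $(\cA,F)$, where $F\subseteq\cA$ contains all ascending members of $\cA$. The coboundary either adds a member of $\cA$ to $F$, or adds a new set to both $\cA$ and $F$.

For a block with $|B|\geq2$ let $L_B=B\cup\{\infty\}$, and put $U_\infty=\cP\setminus U_B$. Define $\omega(h,h')$ to be the sum of $\omega$ over $U_h\times U_{h'}$. This is positive and finite, and the resulting function $w$ on subsets of $B$ is the one we already have. For each $h\in B$ form a couple with threshold $w(h)$, namely $\{h,\bar h\}$ if $\bar h\in B$ and $\{h,\infty\}$ otherwise. A proper subset of $B$ with at least two elements is then ascending exactly when the corresponding split of $L_B$ is. If $B$ itself is ascending, then $\infty$ lies in a couple with threshold less than $w(B)=w(\infty)$, so the family of couples is admissible.

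\begin{lemma}\label{lem:rose}
If some block with at least two elements is not ascending, then $C(\fc,R)$ is acyclic. Otherwise its cohomology lies in degree $d(m)$, where it is
$$\bigotimes_{|B|\geq2}\widetilde H^{|B|-3}(\Asc(L_B)).$$
\end{lemma}

\begin{proof}
The pairs $(\cA,F)$ in which $\cA$ has a non-ascending member span a subcomplex. Filter it by $|\cA|$. For fixed $\cA$, each non-ascending member may independently be in $F$ or not. So the graded piece is a nonempty tensor product of complexes $\F\xrightarrow{\cong}\F$, and the subcomplex is acyclic. This proves the first statement.

The quotient is spanned by the pairs $(\cA,\cA)$ with all members ascending. In the second case it is the tensor product of the augmented cochain complexes of the $\Asc(L_B)$, each graded by the number of splits and shifted by one to account for $B$. By Proposition~\ref{prop:asc} the factor for $B$ has its cohomology in degree $|B|-1$. Now use \eqref{eq:blocks}.
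\end{proof}

\subsection{Proof of Theorem~\ref{thm:strata}}

By Lemma~\ref{lem:rose}, every successive quotient in the filtration of $C(\fc)$ has its cohomology in degree $d(m)$. The long exact sequences therefore break into short exact sequences. Passing to the direct limit, we see that $H^*_c(K_\fc)$ lies in degree $d(m)$, and that it is nonzero as soon as one $C(\fc,R)$ has nonzero cohomology.

Every Grushko tree has $|m|\leq2r-2$. If $|m|=1$ there is a single block. It has $2r-2\geq2$ elements and is closed under $h\mapsto\bar h$, so it is not ascending. Hence $H^*_c(K_\fc)=0$.

Now suppose $2\leq|m|\leq2r-2$. Choose integers $M_i\geq m_i$ with sum $2r-2$. They are positive and their sum is even and at least $2k-2$, so they are the valences of a connected graph, with loops and multiple edges allowed. This graph has first Betti number $n$, so it is $R/G$ for some rose $R$.

Partition the half-edges at the $i$-th vertex into $m_i$ nonempty sets, none of them closed under $h\mapsto\bar h$. If $m_i\geq2$ we do this by separating the two ends of every loop. If $m_i=1$ then $k\geq2$, and the condition holds because the graph is connected.

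Lift each of these sets to a set $B$ of directions at a special vertex $p$. For directions $h,h'$ at $p$ in different orbits,
$$\sum_{g\in G_p}\omega(h,gh')\leq w(h)<\infty.$$
Since $G_p$ is infinite, we can choose the lifts one at a time so that all of the numbers $\omega(h,h')$ with $h,h'\in B$ are as small as we like. For $A\subseteq B$ we have
$$w(A)=\sum_{h\in A}w(h)-2\sum_{\{h,h'\}\subseteq A}\omega(h,h').$$
So we may arrange that $w(A)>w(h)$ whenever $h\in A$ and $|A|\geq2$.

Let $\fc$ be the class of the blowups of $R$ with these blocks; its valence vector is $m$. In a block with $|B|\geq2$ choose $h$ with $\bar h\notin B$. Every set $A$ with $\{h\}\subsetneq A\subseteq B$ is ascending. In particular $B$ is ascending, and the proper subsets of this form span a sphere of dimension $|B|-3$ in $\Asc(L_B)$. Since $\Asc(L_B)$ has no simplices of higher dimension, $\widetilde H^{|B|-3}(\Asc(L_B))\neq0$. By Lemma~\ref{lem:rose}, $C(\fc,R)$ has nonzero cohomology. \qed

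\section{Fouxe-Rabinovitch groups}\label{sec:FR}

\subsection{Assembling the strata}

Let $Y^\circ_\fc\subseteq Y_\fc$ be the set of injective maps $y$. In the coordinates $Y_\fc=\prod_i\widetilde X_i^{m_i}$, it is the open set of tuples whose entries have distinct images in $X$.

\begin{lemma}\label{lem:config}
Extension by zero $H^*_c(Y_\fc^\circ)\to H^*_c(Y_\fc)$ is surjective.
\end{lemma}

\begin{proof}
Write $Y_\fc=Z_1\times\dots\times Z_\ell$, where each $Z_j$ is some $\widetilde X_i$. Let $O_j\subseteq Z_1\times\dots\times Z_j$ be the set of tuples with distinct images in $X$. By induction and the K\"unneth formula, it suffices to show that $H^*_c(O_j)\to H^*_c(O_{j-1}\times Z_j)$ is onto.

The complement of $O_j$ in $O_{j-1}\times Z_j$ is the union of the graphs of the maps $(z_1,\dots,z_{j-1})\mapsto gz_a$, where $Z_a$ and $Z_j$ cover the same $X_i$ and $g\in G_i$. These graphs are disjoint and form a locally finite family. By the long exact sequence of an open subset, it is enough to show that restriction to each graph is zero on $H_c^*$.

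Let $\phi\colon O_{j-1}\to Z_j$ be one of these maps. The complex $Z_j$ is contractible and noncompact, so we can homotope $\phi$ to a constant map and then move that constant along a proper ray. This extends $z\mapsto(z,\phi(z))$ to a map
$$O_{j-1}\times[0,\infty)\to O_{j-1}\times Z_j,$$
which is proper because its first coordinate is $z$. Restriction to the graph thus factors through $H^*_c(O_{j-1}\times[0,\infty))=0$.
\end{proof}

\begin{proposition}\label{prop:split}
There is an isomorphism of graded vector spaces
$$H^*_c(E)\cong\bigoplus_\fc H^*_c(K_\fc)\otimes H^*_c(Y_\fc).$$
\end{proposition}

\begin{proof}
We claim that $K_\fc\times Y_\fc^\circ$ is open in $E$. Consider its preimage in one of the spaces $[0,1]^F\times Y(T)$. If $T\in\fc$, the preimage is defined by the open conditions that $y$ is injective and that $t_e>0$ for each $e\in F$ with a special endpoint. If $T\notin\fc$ and some collapse $T'$ of $T$ is in $\fc$, then two directions of $T'$ lie in a single direction of $T$. No point in the image of $Y(T)\hookrightarrow Y(T')$ is then injective. So the preimage is empty when $T\notin\fc$, and the claim follows.

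If $\fc$ has $|m|=\ell$, we may therefore form the composition
$$H_c^*(K_\fc\times Y^\circ_\fc)\to H^*_c(E_{\leq\ell})\to H^*_c(E_\ell)$$
of extension by zero and restriction. It equals extension by zero into the summand $H^*_c(K_\fc\times Y_\fc)$ given by \eqref{eq:strata}. By Lemma~\ref{lem:config} and the K\"unneth formula, it maps onto that summand. Hence restriction is surjective, and we have short exact sequences
$$0\to H^*_c(E_{\leq\ell-1})\to H^*_c(E_{\leq\ell})\to H^*_c(E_\ell)\to0.$$
The proposition follows by induction on $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FR}]
By Proposition~\ref{prop:E}, $\hFR$ has type $FP_\infty$ and $\sigma(\hFR)$ is the set of degrees in which $H^*_c(E)$ is nonzero. For a class with valence vector $m$, the space $Y_\fc$ has compactly supported cohomology in the degrees $\sum_im_i\cdot\sigma(G_i)$. So Theorem~\ref{thm:strata} and Proposition~\ref{prop:split} give
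$$\sigma(\hFR)=\bigcup_{2\leq|m|\leq2r-2}\Big(2r-2-|m|+\sum_im_i\cdot\sigma(G_i)\Big).$$
The kernel in \eqref{eq:center} is $\Z^z$. Hence $\FR$ has type $FP_\infty$, and $\sigma(\FR)=\sigma(\hFR)-z$ by Lemma~\ref{lem:extension}.
\end{proof}

\begin{example}
For $G=G_1*G_2$ the only valence vector is $(1,1)$, and $\sigma(\hFR)=\sigma(G_1)+\sigma(G_2)$. For $G=G_1*\Z$ only $m_1=2$ contributes, and $\sigma(\hFR)=2\cdot\sigma(G_1)$. This agrees with the fact that $\hFR$ is virtually $G_1\times G_2$ or $G_1\times G_1$. If $n=0$ and every $G_i$ is $\Z$, we get $\sigma(\FR)=\{k-2\}$, in agreement with \cite{BMMM}.
\end{example}

\subsection{Consequences}

\begin{corollary}\label{cor:three}
If all $G_i$ are free, then $\FR$ is pure. If $r\geq3$ and $\sigma(\FR)$ is a singleton for every field, then all $G_i$ are free.
\end{corollary}

\begin{proof}
If $G_i$ is free then $\sigma(G_i)=\{1\}$, which gives the first statement. For the second, let $m=(1,\dots,1)$ if $k\geq2$ and $m=(2)$ if $k=1$. Since $r\geq3$, both $m$ and the vector obtained by increasing any one $m_i$ by $1$ occur in Theorem~\ref{thm:FR}. So $\sigma(G_i)=\{1\}$ for every field. By Lemma~\ref{lem:pure} the group $G_i$ has cohomological dimension one, and it is free by Stallings' theorem.
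\end{proof}

\begin{corollary}\label{cor:McCool}
Let $\mathcal C$ be a finite set of conjugacy classes in a finitely generated free group $G$. The subgroup $\operatorname{Mc}(\mathcal C)$ of $\Out(G)$ fixing each of them is a virtual duality group.
\end{corollary}

\begin{proof}
By \cite{BF} we may assume that $\mathcal C$ is a nonempty set of nontrivial classes. Let $G_1,\dots,G_k$ represent the smallest free factor system that carries $\mathcal C$, and let $\mathcal C_i$ be the part of $\mathcal C$ in $G_i$. Restriction gives an exact sequence
$$1\to\FR\to\operatorname{Mc}(\mathcal C)\to\textstyle\prod_i\operatorname{Mc}(\mathcal C_i)\to1.$$
Guirardel and Levitt \cite{GL15a,GL15b} proved that these groups $\operatorname{Mc}$ have type VF. They also proved that, since $G_i$ is freely indecomposable relative to $\mathcal C_i$, the group $\operatorname{Mc}(\mathcal C_i)$ is virtually an extension of a product of mapping class groups of compact surfaces by a finitely generated abelian group. Mapping class groups are pure \cite{Harer,Ivanov}. The kernel $\FR$ is trivial if $G=G_1$, and is pure in any case by Corollary~\ref{cor:three}. Now apply Lemmas~\ref{lem:extension} and~\ref{lem:pure}.
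\end{proof}

\section{Separators and a normal series for $\Out(\AG)$}\label{sec:separators}

We now return to RAAGs. The homomorphisms in this section are variants of the restriction and projection maps of \cite{CCV,ChV}.

\subsection{Separators and moves}

For $C\subseteq V$ let $\partial C$ be the set of vertices outside $C$ that have a neighbor in $C$.

\begin{definition}
A component $C$ of $\G\setminus S$ is \emph{full} if $\partial C=S$. The set $S$ is a \emph{separator} if $\G\setminus S$ has at least two full components.
\end{definition}

These are the minimal separators of graph theory. The empty set is a separator exactly when $\G$ is disconnected. We will use two observations.
\begin{itemize}
\item If $C$ is a component of $\G\setminus\st(x)$, then $\partial C$ is a separator and $C$ is one of its full components. A second full component contains $x$.
\item The same conclusion holds if $C$ is any component of $\G\setminus S$ for a separator $S$. A second full component of $\G\setminus\partial C$ contains a full component of $\G\setminus S$ other than $C$.
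\end{itemize}

\begin{lemma}\label{lem:invariant}
Let $S$ be a separator. Every element of $\Out^0(\AG)$ has a representative preserving $A_S$. If $C$ is a full component with $|C|\geq2$, the representative can be chosen to preserve $A_{S\cup C}$ as well.
\end{lemma}

\begin{proof}
It is enough to check generators. Inversions preserve both subgroups. Consider a transvection of $v$ by $x$. If $v\in S$, then $\st(x)$ meets two full components, so $x\in S$. If $v\in C$, then $\st(x)$ contains a neighbor of $v$ in $C$, so $x\in S\cup C$. Thus transvections preserve both subgroups.

A partial conjugation by $x$ preserves $A_\Delta$ whenever $x\in\Delta$, so we may assume $x\notin S$. Choose a full component $C'$ that does not contain $x$, taking $C'=C$ if $x\notin C$. Then $(S\cup C')\setminus\st(x)$ is connected. So our outer automorphism is represented by a partial conjugation by $x^{\pm1}$ that fixes $S\cup C'$ pointwise. It preserves $A_{S\cup C}$, because either $C=C'$ or $x\in C$.
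\end{proof}

\begin{definition}
Let $S$ be a separator. An \emph{$S$-move} is one of the following automorphisms, where $x$ is any vertex with $S\subseteq\st(x)$:
\begin{itemize}
\item conjugation of one full component $C$ by $x$, fixing all other vertices;
\item the inversion of $v$, or the transvection of $v$ by $x\neq v$, where $\{v\}$ is a full component.
\end{itemize}
\end{definition}

A move of the first kind is the partial conjugation of $C\setminus\st(x)$ by $x$. List the separators as $S_1,\dots,S_t$ in order of nondecreasing size. Let $N_j\leq\Out^0(\AG)$ be generated by the $S_i$-moves with $i\leq j$, and let $N_0=1$.

\begin{lemma}\label{lem:normal}
Each $N_j$ is normal in $\Out^0(\AG)$.
\end{lemma}

\begin{proof}
For a separator $S$, let $\mathcal H$ consist of $S$ and the sets $C\cup\partial C$, where $C$ runs over all components of $\G\setminus S$ with $|C|\geq2$. Let $D_S$ be the subgroup of $\Out^0(\AG)$ that restricts to a conjugation on $A_\Delta$ for every $\Delta\in\mathcal H$. By Lemma~\ref{lem:invariant}, applied to $S$ and to each $\partial C$, the conjugacy classes of these $A_\Delta$ are invariant. So $D_S$ is normal. It contains all $S$-moves. We will show that it is generated by products of $S'$-moves with $S'\subseteq S$. It then follows that $N_j=D_{S_1}\cdots D_{S_j}$ is normal.

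We apply Theorem~\ref{thm:DW}. If an inversion or transvection of $v$ lies in $D_S$, its action on homology shows that $v$ lies in no member of $\mathcal H$. So $\{v\}$ is a component of $\G\setminus S$, and the automorphism is a $\lk(v)$-move.

Suppose that the partial conjugation of $J$ by $x$ lies in $D_S$. If $u\in J$ and $u'\notin J\cup\st(x)$, then $u,u',x$ are pairwise nonadjacent, and $uu'$ is not conjugate to its image $xux^{-1}u'$. So for each $\Delta\in\mathcal H$, the set $\Delta\setminus\st(x)$ is either contained in $J$ or disjoint from it. Replacing $J$ by its complement in $\G\setminus\st(x)$ inverts the outer class, so we may assume $J\cap S=\emptyset$.

If $J$ meets a component $C$ of $\G\setminus S$, then $J$ contains $(C\cup\partial C)\setminus\st(x)$. For $|C|\geq2$ this is what we have just shown, and for $|C|=1$ it holds because $J$ is a union of components of $\G\setminus\st(x)$. Since $J\cap S=\emptyset$, we get $\partial C\subseteq\st(x)$. Our partial conjugation is therefore the product of the conjugations of these components $C$ by $x$, and each of them is a $\partial C$-move.
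\end{proof}

\subsection{The quotients}

\begin{lemma}\label{lem:top}
The group $\Out^0(\AG)/N_t$ is an extension of a product of groups $\GL(n_i,\Z)$ by a finitely generated nilpotent normal subgroup. The image of $U^0(\AG)$ in it is finite.
\end{lemma}

\begin{proof}
Let $W$ be the set of vertices whose link is not a separator. Since $\{v\}$ is always a full component of $\G\setminus\lk(v)$, the group $N_t$ contains the inversions and transvections of all vertices outside $W$. It also contains all partial conjugations.

Suppose there is a transvection of $v\in W$ by $x$. Then $x$ is adjacent to $v$, since otherwise it would lie in a second full component of $\G\setminus\lk(v)$. Moreover $x\in W$, because $v\in\lk(x)$ has no neighbor outside $\st(x)$. The vertex $v$ together with all such $x$ spans a clique.

Let $M\leq\Aut(\AG)$ be generated by the inversions and transvections of vertices in $W$. It sends each $v\in W$ into the abelian group generated by this clique, and it fixes the other vertices. So $M$ acts faithfully on the subgroup $\Z^W$ of $H_1(\AG)$, while $N_t$ acts trivially there. Hence $\Out^0(\AG)/N_t\cong M$. The relation $\lk(v)\subseteq\st(x)$ is a preorder on $W$. With respect to it $M$ is block triangular, with a full diagonal block $\GL(n_i,\Z)$ for each equivalence class. This proves the first statement. There are no folds of vertices in $W$, so the image of $U^0(\AG)$ is generated by inversions.
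\end{proof}

Now fix a separator $S=S_j$ and put $\Lambda=\lk(S)$. Every vertex of $\Lambda$ lies in a full component. We sort the full components into three types.
\begin{itemize}
\item There are $n$ single vertices. These lie in $\Lambda$.
\item There are $k$ larger components $C_1,\dots,C_k$ that meet $\Lambda$. Put $\Lambda_i=\Lambda\cap C_i$.
\item The set $\cE$ of remaining full components consists of those disjoint from $\Lambda$.
\end{itemize}
Then
\begin{equation}\label{eq:link}
A_\Lambda=A_{\Lambda_1}*\dots*A_{\Lambda_k}*F_n.
\end{equation}
Let $\FR_S$ be the Fouxe-Rabinovitch group of this decomposition. Let $P_S$ be the group of tuples $(\Psi,(\beta_C)_{C\in\cE})$, where $\Psi\in\FR_S$ and each $\beta_C\in\Aut(A_\Lambda)$ represents $\Psi$. There is an exact sequence
\begin{equation}\label{eq:PS}
1\to\Inn(A_\Lambda)^{\cE}\to P_S\to\FR_S\to1.
\end{equation}

\begin{proposition}\label{prop:quotient}
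There is a homomorphism $N_j/N_{j-1}\to P_S$ with polycyclic kernel, under which the image of $N_j\cap U^0(\AG)$ has finite index.
\end{proposition}

\begin{proof}
\emph{The homomorphism.} An automorphism that preserves $A_S$ preserves its normalizer $A_S\times A_\Lambda$, and so induces an automorphism of the quotient $A_\Lambda$. By Lemma~\ref{lem:invariant} this defines a homomorphism $\Out^0(\AG)\to\Out(A_\Lambda)$. For $C\in\cE$ we may require the representative to preserve $A_{S\cup C}$ too. This subgroup is its own normalizer, and it meets $A_S\times A_\Lambda$ in $A_S$. So the representative is now unique up to conjugation by $A_S$, and the induced automorphism of $A_\Lambda$ is well-defined. Together these maps give a homomorphism
$$\rho\colon\Out^0(\AG)\to\Out(A_\Lambda)\times\Aut(A_\Lambda)^{\cE}.$$

\medskip\noindent\emph{Earlier moves.} We show that $\rho(N_{j-1})=1$. Let $S'=S_i$ with $i<j$, and choose $s\in S\setminus S'$. If $\lk(v)=S'$ then $v\notin\Lambda$. An inversion or transvection of $v$ therefore fixes $\Lambda$ pointwise. It also preserves $A_S$ and each $A_{S\cup C}$, so it lies in $\ker\rho$.

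Next consider an $S'$-move that conjugates by $x$. The representatives found in Lemma~\ref{lem:invariant} are partial conjugations by $x^{\pm1}$. If $x\notin\Lambda$ they induce the identity on $A_\Lambda$, as one sees by killing all generators outside $\Lambda$. Suppose $x\in\Lambda$. The vertices of $\Lambda\setminus\st(x)$ and the components $C\in\cE$ are disjoint from $\st(x)$, which contains $S'$, and each of them is adjacent to $s$. So they all lie in one component of $\G\setminus S'$. The move thus has a representative that fixes $S$, $\Lambda$ and every $C\in\cE$ pointwise, and again it lies in $\ker\rho$.

\medskip\noindent\emph{The image.} Let $Z=Z(A_S)$, so that the vertices $x$ with $S\subseteq\st(x)$ generate $Z\times A_\Lambda$. Let $\mathcal B\leq\Aut(\AG)$ be generated by the $S$-moves. Every $\alpha\in\mathcal B$ fixes $S$ and the non-full components pointwise, preserves $Z\times A_\Lambda$, and acts on each full component $C$ with $|C|\geq2$ as conjugation by some $g_C\in Z\times A_\Lambda$. Using a bar for reduction modulo $Z$, we have
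$$\rho(\alpha)=\big([\bar\alpha],(\ad(\bar g_C)^{-1}\bar\alpha)_{C\in\cE}\big)\in P_S.$$
So $\rho$ induces a homomorphism $N_j/N_{j-1}\to P_S$.

Inversions and moves with $x\in\Lambda$ lie in $U^0(\AG)$. Those that conjugate a component in $\cE$ map onto a generating set of $\Inn(A_\Lambda)^\cE$. The others induce on $A_\Lambda$ the conjugations of the factors $A_{\Lambda_i}$ by vertices of $\Lambda$, and all inversions, transvections and conjugations of the basis elements of $F_n$. By Theorem~\ref{thm:DW}, applied as in Lemma~\ref{lem:normal}, these generate $\FR_S\cap\Out^0(A_\Lambda)$. This subgroup has finite index in $\FR_S$.

\medskip\noindent\emph{The kernel.} For $h\in A_\Lambda$ let $c_h$ be the automorphism that conjugates all full components by $h$ and fixes the other vertices. The map $h\mapsto c_h$ is a homomorphism to $\mathcal B$. For $x\in\Lambda$, the outer class of $c_x^{-1}$ is represented by conjugating all non-full components by $x$. So every $c_h$ represents an element of $N_{j-1}$.

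If $\alpha\in\mathcal B$ and $\rho(\alpha)=1$, then $\bar\alpha=\ad(h)$ for some $h$, and modulo $N_{j-1}$ we may replace $\alpha$ by $c_h^{-1}\alpha$. The kernel of $N_j/N_{j-1}\to P_S$ is therefore a quotient of
$$\mathcal B'=\{\alpha\in\mathcal B\mid\bar\alpha=1\text{ and }\rho(\alpha)=1\}.$$
Let $\alpha\in\mathcal B'$. For $C\in\cE$ we have $\bar g_C\in Z(A_\Lambda)$. The element $\bar g_{C_i}$ centralizes the free factor $A_{\Lambda_i}$, so it lies in $Z(A_{\Lambda_i})$. Each of the $n$ single vertices $v$ is sent to $vz_v$ with $z_v\in Z$, and $\alpha\mapsto(z_v)_v$ is a homomorphism $\mathcal B'\to Z^n$. An element of its kernel fixes $Z\times A_\Lambda$ pointwise and is determined by the elements $g_C$, each of which lies in a fixed finitely generated abelian group. Composition multiplies the $g_C$, so this kernel is finitely generated and abelian. Thus $\mathcal B'$ is polycyclic.
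\end{proof}

\section{Duality for $\Out(\AG)$}\label{sec:duality}

\subsection{The nonzero degrees}

For a separator $S$, with the notation of \eqref{eq:link}, define
$$\Sigma_S=|\cE|\cdot\sigma(A_\Lambda)\;+\;\bigcup_m\;\sum_{i=1}^km_i\cdot\big(\sigma(A_{\Lambda_i})-1\big).$$
Here $m$ runs over the $k$-tuples of positive integers with $2\leq|m|\leq2(k+n)-2$. If $k=0$ or $k+n\leq1$, the union is to be replaced by $\{0\}$. By \eqref{eq:JM} the set $\Sigma_S$ can be read off from $\G$.

\begin{theorem}\label{thm:degrees}
Let $H$ be $\Out(\AG)$ or $U(\AG)$. For every field, $\sigma(H)$ is the translate of $\sum_S\Sigma_S$ whose largest element is $\vcd(H)$. The sum is over all separators of $\G$, and is $\{0\}$ if there are none.
\end{theorem}

For $\Out(\AG)$, the virtual cohomological dimension is computed by the algorithm of Day, Sale and Wade \cite{DSW}.

\begin{proof}
Let $H^0$ be $\Out^0(\AG)$ or $U^0(\AG)$, and consider the normal series formed by the subgroups $H^0\cap N_j$. By Lemma~\ref{lem:top} the top quotient is pure. By Proposition~\ref{prop:quotient}, the quotient corresponding to $S$ has a polycyclic normal subgroup with quotient of finite index in $P_S$.

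The group $\FR_S$ is $\Out(F_n)$ if $k=0$ and is finite if $k+n\leq1$, so in these cases it is pure. In all other cases it is covered by Theorem~\ref{thm:FR}. Also $A_\Lambda\cong Z(A_\Lambda)\times\Inn(A_\Lambda)$. All of the groups involved have type $FP_\infty$, so we may apply Lemma~\ref{lem:extension} to \eqref{eq:PS} and then to the series. This shows that $\sigma(H)$ is a translate of $\sum_S\Sigma_S$ by an integer that does not depend on the field. The largest element of each $\Sigma_S$ does not depend on the field either. By Lemma~\ref{lem:pure}, the largest element of $\sigma(H)$ is $\vcd(H)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

A sum of nonempty sets of integers is a singleton if and only if each summand is. By Lemma~\ref{lem:pure} and Theorem~\ref{thm:degrees}, conditions (1) and (2) are therefore both equivalent to the statement that every $\Sigma_S$ is a singleton for every field.

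Fix $S$ and put $r=k+n$. By \eqref{eq:JM} and Corollary~\ref{cor:three}, the set $\Sigma_S$ is a singleton for every field if and only if the following hold.
\begin{itemize}
\item[(a)] If $\cE\neq\emptyset$, then $\Lambda$ is Cohen--Macaulay.
\item[(b)] If $r=2$, then each $\Lambda_i$ is Cohen--Macaulay.
\item[(c)] If $r\geq3$, then $\Lambda$ has no edges.
\end{itemize}
We claim that this says exactly that $\Lambda\setminus C$ is Cohen--Macaulay for every full component $C$. For $C\in\cE$ we have $\Lambda\setminus C=\Lambda$, which accounts for (a). If $C$ meets $\Lambda$, then $\Lambda\setminus C$ is the disjoint union of the other $r-1$ nonempty pieces of $\Lambda$. For $r=1$ it is empty and there is no condition. For $r=2$ it is the other piece, which accounts for (b). For $r\geq3$ it is disconnected, so it is Cohen--Macaulay only if it has no edges. As $C$ varies, this accounts for (c).

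Finally, a full component $C$ of $\G\setminus S$ is a component of $\G\setminus\st(u)$ if and only if $u\in\Lambda\setminus C$. So $\Lambda\setminus C$ is either empty or equal to $\Theta(C)$. Conversely, every component $C$ of the complement of a star is a full component for the separator $\partial C$. This proves that (1), (2) and (3) are equivalent.

By Lemma~\ref{lem:extension}, $\sigma(\Aut(\AG))$ is $\sigma(\AG)+\sigma(\Out(\AG))$ shifted down by the rank of $Z(\AG)$. The statement about $\Aut(\AG)$ now follows from \eqref{eq:JM} and Lemma~\ref{lem:pure}. \qed

\subsection{Examples}

\begin{example}
If $\G$ is connected then $\partial C\neq\emptyset$, so each $\Theta(C)$ lies in the link of a vertex. If $\G$ also has no triangles, then $\Theta(C)$ has no edges and $\G$ is Cohen--Macaulay. So $\Out(\AG)$ and $\Aut(\AG)$ are both virtual duality groups. If $\G$ is connected and has no $4$-clique, then $\Out(\AG)$ is a virtual duality group if and only if every $\Theta(C)$ is either connected or edgeless.
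\end{example}

\begin{example}
Suppose $\G$ has at least three components. Applying (c) to the empty separator shows that $\Out(\AG)$ is a virtual duality group if and only if $\AG$ is free.
\end{example}

\begin{example}
The smallest graph that is not Cohen--Macaulay is the disjoint union of an edge and a vertex. So duality holds for $\Out(\AG)$ whenever $\G$ has at most four vertices, except when $\AG=\Z^2*F_2$. For this group Theorem~\ref{thm:FR} gives $\sigma(\FR)=\{4,5,6\}$, and $\Out(\AG)/\FR\cong\GL(2,\Z)$. Hence $\Out(\Z^2*F_2)$ has cohomology with group ring coefficients in degrees $5$, $6$ and $7$, and in no others.
\end{example}

\end{document}
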